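\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cop}{C_{\mathrm{op}}}
\DeclareMathOperator{\dfc}{def}
\DeclareMathOperator{\poly}{poly}

\title{A Deterministic $(34/33+\varepsilon)$-Approximation for\\
Nonpreemptive Throughput Maximization,\\
with Optimal Dependence on the Number of Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
In unweighted nonpreemptive throughput maximization, as many jobs as possible
must be executed within their time windows on $M$ identical machines. We give
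a deterministic polynomial-time algorithm with approximation factor
$\min\{34/33,\,1+O(\log(2M)/M)\}+\varepsilon$. The first term improves the
randomized factor $12/11+\varepsilon$ of Cherniavskii et al.~\cite{CKK26}.
The second improves the factor $1+O(\sqrt{\log M/M})+\varepsilon$ of Im, Li,
and Moseley~\cite{ILM20}. Its order is optimal: for some $c>0$ and every
sufficiently large fixed $M$, it is NP-hard to achieve the factor
$1+c\log M/M$.
\end{abstract}

\section{Introduction}
Rounding a fractional schedule gives some jobs two execution slots and leaves
others with none. A surplus slot helps only if a missing job fits into it, and
in the hard instances the missing jobs are very slightly too long. An
algorithm can correlate its choices so that no surplus arises, hand the
surplus to shorter jobs, or pay for a little extra room. We balance these
three responses, and we determine how fast the unavoidable loss decays as
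machines are added.

An instance consists of $M$ identical machines and $n$ jobs. Job $j$ is
described by integers $p_j>0$, $r_j$, and $d_j$, written in binary. To
schedule it is to reserve one machine for an interval of length $p_j$ inside
its window $[r_j,d_j)$. Reservations on a machine may not overlap. We denote
the largest number of jobs that can be scheduled by $\OPT$ and the input
length by $N$.

Recent algorithms cut time into blocks, choose a configuration for each block
from a linear program, and match jobs to the resulting slots. Armbruster,
Grandoni, Tinguely, and Wiese~\cite{AGTW26} obtained the factor
$4/3+\varepsilon$ in this way. Tong and Xu~\cite{TX26} lowered it to
$17/13+\varepsilon$, and Cherniavskii, Koshelev, Kupavskii, Moiseev, Ozhegov,
and Shekhovtsov~\cite{CKK26} to $12/11+\varepsilon$. For large $M$, all three
papers call the algorithm of Im, Li, and Moseley~\cite{ILM20}. We improve the
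guarantee in both ranges of $M$.

\subsection{Results and comparison}
\begin{theorem}\label{thm:main}
Fix $\varepsilon>0$. A deterministic algorithm with running time
$n^{O_\varepsilon(1)}\poly(N)$ schedules at least
\[
 \left(1-\min\left\{\frac1{34},\ \frac{9\log_2M+22}{M}\right\}
 -\varepsilon\right)\OPT
\]
jobs, for every number $M$ of identical machines given in the input. In
particular, the problem has a deterministic
$(34/33+\varepsilon)$-approximation.
\end{theorem}

\begin{theorem}\label{thm:hard}
There are constants $c>0$ and $M_0$ with the following property. For every
fixed $M\ge M_0$, it is NP-hard to distinguish instances with $\OPT=n$ from
instances with $\OPT\le(1-c\log M/M)n$, even when all times are polynomially
bounded.
\end{theorem}

Unless $\mathrm P=\mathrm{NP}$, the approximation threshold on $M$ machines is
therefore $1+\Theta(\log M/M)$ as $M\to\infty$. We do not determine the exact
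threshold for any particular $M$, and we do not claim that $34/33$ is best
possible. The exponent in our running time grows faster with $1/\varepsilon$
than the one in~\cite{CKK26}.

\begin{table}[ht]
\centering\small
\begin{tabular}{@{}lccc@{}}
\toprule
Result & Machines & Approximation factor & Type\\
\midrule
Armbruster et al.~\cite{AGTW26} & Any & $4/3+\varepsilon$ & Randomized\\
Tong--Xu~\cite{TX26} & Any & $17/13+\varepsilon$ & Randomized\\
Cherniavskii et al.~\cite{CKK26} & Any & $12/11+\varepsilon$ & Randomized\\
Theorem~\ref{thm:main} & Any & $34/33+\varepsilon$ & Deterministic\\
\midrule
Im--Li--Moseley~\cite{ILM20} & Large $M$ & $1+O(\sqrt{\log M/M})+\varepsilon$ & Randomized\\
Theorem~\ref{thm:main} & Large $M$ & $1+O(\log M/M)+\varepsilon$ & Deterministic\\
Theorem~\ref{thm:hard} & Large $M$ & $1+\Omega(\log M/M)$ & NP-hardness\\
\bottomrule
\end{tabular}
\caption{Bounds for polynomial-time algorithms on identical machines.}
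\end{table}

\subsection{The tradeoffs behind the improvement}
Suppose a job has fractional mass $a$ in the first block of its window and
$b$ in the last. Independent sampling duplicates it with probability
$ab\le(a+b)/4$. Sampling the two blocks jointly removes this loss, but we can
sample jointly only within groups of bounded size.

We decide which jobs to protect by means of prices. Each job receives a price
$u\in[0,1]$. Its spare slot is worth $y$, the highest price of a job that can
use it, so a duplication costs only $\lambda=u-y$. The jobs whose interval
$(y,u]$ contains a given level have noncrossing boundary pairs, and two such
families can be protected together. Two random levels at distance $1/2$ miss
an interval of length $\lambda\le1/2$ with probability $1-2\lambda$. The loss
per unit of mass is then at most $\lambda(1-2\lambda)/4\le1/32$. For this to
work, different pairs of levels must be used side by side in one grouping.
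Lemma~\ref{lem:coordination} constructs such a grouping.

To pass $1/32$ we use the schedules inside the blocks. Jobs whose windows lie
in one block divide a machine into compartments. The other jobs of a
compartment can be pushed to its two ends. Deleting the longest one then
creates room to lengthen all its spare slots, and lengthened slots turn out to
be reusable at almost no loss. Thus a large compartment is cheap to repair,
while a small one comes with a local job that is never duplicated.

\paragraph{An accounting example.}
Consider a compartment with $s$ jobs, together with the local job that ends
it. We delete its longest job with probability $\kappa$. A duplication is
costly only if this happens at neither end of the duplicated job. If all
compartments are alike, these $s+1$ jobs lose
\[
 \kappa+(1-\kappa)^2s/32 .
\]
For $s=16$, the best choice is $\kappa=0$, and $17$ jobs lose $1/2$. For
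$s=32$, it is $\kappa=1/2$, and $33$ jobs lose $3/4$. No $s$ gives a larger
rate than $1/34$.

\paragraph{Many machines.}
For large $M$ we round a time-indexed relaxation iteratively. Each round
divides the fractional mass by about four and raises the load by a constant.
After $O(\log M)$ rounds we discard the remainder and $O(\log M)$ machines.
The lower bound shows that this logarithm is a real discrepancy. We represent
a Boolean variable by $M$ parallel choices, arranged so that every balanced
mixture of its two values loses $\Omega(\log M)$ jobs.

\subsection{Relation to previous techniques}
Blocks and their configuration LP are due to Chuzhoy, Ostrovsky, and
Rabani~\cite{COR06}. Superblocks, job--slot matching, and the cutting of mass
into portions come from~\cite{AGTW26}, and repairs between crossing jobs
from~\cite{TX26}. From~\cite{CKK26} we take the preprocessing lemma, the local
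tables, the use of a repair flow, and the separate reservation of interior and
repair capacity. That paper stops after two coordination steps because its
separator handles only two graphs. The price iteration, the mixing of many
pairs of noncrossing families, and the compartments replace those steps here.
The iteration is of Frank--Wolfe type~\cite{FW56}. The mixing is modeled on
swap rounding~\cite{CVZ10} and uses window minima as in
winnowing~\cite{SWA03}.

Our rounding for many machines adapts the iterated grouping of Karmarkar and
Karp~\cite{KK82} and of Bansal and Kulkarni~\cite{BK15}. The lower bound uses
a variant of the three permutations of Newman, Neiman, and
Nikolov~\cite{NNN12}. Its starting formulas are built from standard PCP
components and the monotone expanders of Bourgain and Yehudayoff~\cite{BY13}.
The compatibility of monotonicity with replacement products was used by Dvir
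and Wigderson~\cite{DW10}.

\paragraph{Organization.}
Section~\ref{sec:model} introduces the relaxation and the compartments.
Section~\ref{sec:prices} computes the prices, and Section~\ref{sec:matching}
turns them into a schedule. Section~\ref{sec:main} treats many machines and
proves Theorem~\ref{thm:main}. Section~\ref{sec:hard} proves
Theorem~\ref{thm:hard}. Two structural lemmas are proved in
Appendices~\ref{app:coordination} and~\ref{app:formulas}.

\section{Model and a relaxation with lengthened slots}\label{sec:model}
We may assume that $p_j\le d_j-r_j$ for all $j$ and that $n>M$. Let $Q\ge100$
be an integer and $\delta=1/Q$. In
Sections~\ref{sec:model}--\ref{sec:matching} we assume $M<5000$, and
$O(\cdot)$ without a subscript hides only absolute constants.

We follow the terminology of~\cite{CKK26}. The horizon is divided into
half-open \emph{blocks}, and runs of consecutive blocks form
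\emph{superblocks}. The first and last blocks meeting the window of $j$ are
its \emph{release block} and \emph{deadline block}; both are called
\emph{boundary blocks}. The job is \emph{local} if they coincide. A job is
\emph{eligible} in its boundary blocks and in each block whose superblock lies
in its window. Its occurrences outside its boundary blocks are
\emph{interior}.

\begin{lemma}[{Preprocessing, \cite[Lemma~C.1]{CKK26}}]\label{lem:pre}
Fix $M$, $\delta$, and a computable function $D(K)\ge1$. In polynomial time, a
deterministic algorithm finds either an optimal schedule or $Q$ candidates.
A candidate consists of blocks $\mathcal B$, superblocks $\mathcal S$, and a
cap $K$ bounded in terms of $M,\delta,D$. For some candidate there is a
schedule $J'$ that runs each of its jobs inside an eligible block, has at most
$K$ jobs per block over all machines, and satisfies
\[
 |J'|\ge(1-2\delta)\OPT,\qquad |\mathcal B|\le\delta|J'|,\qquad
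 KD(K)|\mathcal S|\le\delta^3|J'| .
\]
\end{lemma}

Our function $D$ is given in~\eqref{eq:constants}. A \emph{configuration} of a
block is a set of at most $K$ eligible jobs that can be scheduled in it. We
enumerate the configurations and store a schedule for each. The relaxation
of~\cite{CKK26} has a distribution $x_B$ on the configurations of each block
$B$. For each set $G$ of at most $D$ blocks it also has a \emph{table}
$\mu_G$: a distribution on tuples of pairwise disjoint configurations, with
marginals $x_B$ for $B\in G$. Each job has total marginal at most one, and the
objective $F$ is the sum of these totals.

This LP has polynomial size, and $J'$ is feasible for it. Among the candidates
with $|\mathcal B|\le\delta F$ and $KD|\mathcal S|\le\delta^3F$, take one with
largest $F$. With $m=|\mathcal B|$ we obtain
\begin{equation}\label{eq:LP}
 F\ge(1-2\delta)\OPT,\qquad m\le\delta F,\qquad F\le Km,\qquad
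 |\mathcal S|\le m/D .
\end{equation}
In particular $K\ge100$, and a loss of $O(m)$ jobs is an accuracy loss.

\subsection{Compartments and slots}
On each machine, the local jobs of a stored schedule cut the block into
intervals, called \emph{compartments}. An \emph{outcome} consists of a
configuration for each block and the following independent choices. A
compartment with $s$ jobs is \emph{opened} with probability $\kappa_s$, where
$\kappa_s=0$ for $s\le16$ and $\kappa_s=1-16/s$ otherwise. A block is
\emph{split} with probability $1/K$.

Each occurrence of a job $k$ provides a \emph{slot} in its block. The slot has
length $(1+1/K)p_k$ if it lies in an open compartment, and $p_k$ otherwise. A
split block $B$ provides, in addition, $Y=K^5$ slots of length $|B|/Y$, called
\emph{pieces}. A job $j$ is \emph{compatible} with its own slots, and with
every slot of length at least $p_j$ whose block lies in its window.

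\begin{lemma}[Realization]\label{lem:realize}
A matching of jobs to compatible slots can be turned into a feasible schedule,
losing at most one job per open compartment and $K$ jobs per split block.
\end{lemma}
\begin{proof}
In a split block, keep only the jobs matched to pieces and run them
consecutively. In the other blocks, slots outside open compartments keep their
stored positions.

In an open compartment, discard the job matched to a longest slot. There are
fewer than $K$ other slots, so their lengthened sizes sum to at most the
length of the compartment. Pack the jobs that use their own slot in their
release block against the right end, in the stored order. They move only to
the right, and their deadlines lie beyond the block. Symmetrically, pack the
jobs that use their own slot in their deadline block against the left end. The
window of every remaining job contains the block, so these jobs can run in the
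middle.
\end{proof}

Give a closed compartment status $0$ and an open one status $1$. For a
nonlocal job $j$, let $a_j^o$ and $b_j^o$ be the probabilities that it occurs
with status $o$ in its release and deadline blocks. Let $c_j$ be its total
interior marginal. For $\omega=(o,o')\in\{0,1\}^2$ put
\[
 a_j=a_j^0+a_j^1,\quad b_j=b_j^0+b_j^1,\quad
 h_j^\omega=a_j^ob_j^{o'},\quad h_j=a_jb_j,\quad g_j=h_j^{00}.
\]
Let $\Cop$ be the expected number of open compartments.

\begin{lemma}[Accounting]\label{lem:account}
We have $\Cop+\frac18\sum_jg_j\le(F+Mm)/34$.
\end{lemma}
\begin{proof}
Write $a_j^0+b_j^0=\sum x(1-\kappa)$, summing over the configurations of the
boundary blocks that contain $j$. Here $x$ is the probability of the
configuration and $\kappa$ is the opening probability of the compartment of
$j$. Since $\sum x\le1$, Cauchy--Schwarz gives
$g_j\le(a_j^0+b_j^0)^2/4\le\sum x(1-\kappa)^2/4$. The left side of the lemma
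is therefore at most the expected sum of $\kappa_s+s(1-\kappa_s)^2/32$ over
all compartments.

For $s\le16$ this term is $s/32\le(s+1)/34$. For $s\ge17$ it is $1-8/s$, which
is at most $(s+1)/34$ because $(s-16)(s-17)\ge0$. A configuration has at most
$M$ more compartments than local jobs. Hence the expected sum of $s+1$ is at
most $F+Mm$.
\end{proof}

\section{Pricing and coordinating the boundary blocks}\label{sec:prices}
Two edges on a linearly ordered vertex set \emph{cross} if their ends are four
distinct vertices that alternate. A noncrossing family on $\nu$ vertices is
outerplanar, so it joins at most $2\nu$ pairs of distinct vertices. Given
families $E_1,\dots,E_{2K}$, the \emph{coverage} $\chi_e$ of an edge is the
fraction of indices $s\in\{1,\dots,K\}$ with $e\in E_s\cup E_{s+K}$.
Appendix~\ref{app:coordination} proves that a single grouping can imitate this
coverage.

\begin{lemma}[Coordination]\label{lem:coordination}
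There is a computable integer $D_0=D_0(K)$ with the following property.
Consider a multigraph on the vertices $1,\dots,\nu$, with loops allowed, whose
edge weights $w_e\ge0$ sum to at most one at each vertex. Let
$E_1,\dots,E_{2K}$ be noncrossing families, and let $v_e\in\mathbb Q^R$ satisfy
$\|v_e\|_1\le3w_e$. In polynomial time one can partition the vertices into
groups of size at most $D_0$ and find an edge set $I$ such that the edges of
$I$ between different groups weigh at most $\nu/K$, and
\[
 \Bigl\|\sum_e(\one_I(e)-\chi_e)v_e\Bigr\|_1\le3KD_0\sqrt{R\nu}.
\]
\end{lemma}

Define the constants
\begin{equation}\label{eq:constants}
 L_0=1,\qquad L_{i+1}=K^{11}D_0^2L_i^2,\qquad D(K)=L_{2K^2+2}.
\end{equation}
For $i\le2K^2+2$, let $\cP_i$ cut each superblock, from the left, into
\emph{parts} of $L_i$ blocks; the last part may be shorter. These partitions
are nested, and $|\cP_i|\le2m/L_i$ by~\eqref{eq:LP}. A job \emph{reaches} a
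block at $\cP_i$ if its window contains the part of that block. It then
reaches the block at every finer partition.

From now on an \emph{edge} is a nonlocal job with $h_j>0$. Its ends are its
boundary blocks, and its weight is $h_j$. The total weight is at most
$F/4\le Km/4$, and the weight at one block is at most $K$. Both ends of $j$
have length at least $p_j$. Edges cross \emph{at $\cP_i$} if they cross after
each part is contracted to a vertex. In that case each of them reaches an end
of the other.

For a vector $z$ with entries in $[0,1]$, the \emph{repair network} at $\cP_i$
gives each edge $j$ the demand $z_jh_j$. There are two kinds of resources.
\begin{itemize}
\item Resource $(k,\omega)$ has supply $z_kh_k^\omega$. It is adjacent to $j$
if $j$ reaches an end of $k$ at which the slot of $k$, under the statuses
$\omega$, has length at least $p_j$.
\item The pieces of a block $B$ form a resource with supply $Y/K=K^4$. It is
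adjacent to $j$ if $j$ reaches $B$ and $Yp_j\le|B|$.
\end{itemize}
The \emph{deficiency} $\dfc_i(z)$ is the total demand minus the maximum flow.
By max-flow/min-cut, it is the maximum, over edge sets $U$, of the demand of
$U$ minus the supply of its neighborhood $\Gamma(U)$. Replacing $z$ by $z'$
changes it by at most $\sum_jh_j|z_j-z_j'|$.

\begin{lemma}[Prices]\label{lem:prices}
In polynomial time one can find $t\le K^2$ and families $E_1,\dots,E_{2K}$,
each noncrossing at $\cP_{2t}$, whose coverage satisfies
\[
 \dfc_{2t+1}(1-\chi)\le\frac18\sum_jg_j+3m .
\]
\end{lemma}
\begin{proof}
We describe an iteration, bound its length by a potential, and read the
families from its final prices. Let $\Phi(\lambda)$ equal $\lambda$ for
$\lambda\le0$, $\lambda-\lambda^2$ on $[0,1/2]$, and $1/4$ for
$\lambda\ge1/2$. Then
\begin{equation}\label{eq:Phi}
 0\le\Phi'\le1,\qquad \lambda\Phi'(\lambda)\le\tfrac18,\qquad
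 \Phi(\lambda+\eta)\ge\Phi(\lambda)+\eta\Phi'(\lambda)-\eta^2 .
\end{equation}

\paragraph{The iteration.}
Each edge has a price $u_j\in[0,1]$, initially zero. In round $t=0,1,\dots$,
let $y_k$ be the largest price of an edge adjacent to $(k,00)$ at $\cP_{2t}$,
or zero if there is none. Put $\lambda_k=u_k-y_k$.

Call $k$ \emph{free} if its ends lie in one part of $\cP_{2t}$. Also call it
free if $u_k>0$ and it has a \emph{witness}: an edge $j$ joining the same two
parts, with $u_j>0$ and $Y^2p_j\le p_k$. Put $z_k=0$ for free edges and
$z_k=\Phi'(\lambda_k)$ for the others.

Stop if $\dfc_{2t+1}(z)\le\frac18\sum g_j+2m$. Otherwise compute a set $U$
attaining the deficiency, and replace $u$ by $(1-\alpha)u+\alpha\one_U$, where
$\alpha=1/(2K)$. Positive prices stay positive and the partitions get coarser,
so free edges stay free.

\paragraph{Edges with unused lengthened slots become free.}
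Consider a round that does not stop, and take $\Gamma(U)$ at $\cP_{2t+1}$. Put
$\xi_k=\one_U(k)-\one[(k,00)\in\Gamma(U)]$. Let $Z$ consist of the nonfree
$k\in U$ such that $(k,\omega)\notin\Gamma(U)$ for some $\omega\ne00$. Then
\begin{equation}\label{eq:split}
 \dfc_{2t+1}(z)\le\sum_kz_kg_k\xi_k+\sum_{k\in Z}(h_k-g_k).
\end{equation}
We claim that the edges of $Z$ that are still nonfree in round $t+1$ weigh at
most $m$.

The set $Z$ is noncrossing at $\cP_{2t+2}$, since the shorter of two crossing
edges is adjacent to all resources of the longer one. So the edges in question
join at most $2|\cP_{2t+2}|$ pairs of distinct parts. Their new prices are
positive. Hence processing times within one pair differ by a factor less than
$Y^2=K^{10}$, and they fall into at most $K^2$ classes of ratio $1+1/K$.
Divide each class in two according to an end that is open under $\omega$.

Take a subclass whose open end is the release block; the other case is
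symmetric. All its release blocks lie in one part of $\cP_{2t+1}$. Otherwise a
member $j$ released in an earlier part would reach the release block of a
member $k$, and $p_j\le(1+1/K)p_k$ would put $(k,\omega)$ in $\Gamma(U)$. A
subclass therefore weighs at most $KL_{2t+1}$. The total is at most
$8K^3mL_{2t+1}/L_{2t+2}\le m$, as claimed.

\paragraph{A potential bounds the number of rounds.}
Let
\[
 \Psi=\sum_{k\text{ free}}h_k+\sum_{k\text{ nonfree}}g_k\Phi(\lambda_k).
\]
Initially $\Psi\ge0$, and always $\Psi\le Km/4$. Coarsening only removes
adjacencies, so the new value of $\lambda_k$ is at least
$\lambda_k+\alpha(\xi_k-\lambda_k)$. An edge that becomes free adds at least
$h_k-g_k$ more. These additions are nonnegative, so by the claim they total at
least $\alpha(\sum_Z(h_k-g_k)-m)$. Using $|\xi_k-\lambda_k|\le2$,
\eqref{eq:Phi}, and~\eqref{eq:split}, we see that $\Psi$ grows by at least
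\[
 \alpha\Bigl(\dfc_{2t+1}(z)-\frac18\sum_kg_k-m\Bigr)-\alpha^2Km
 \ge\frac m{4K}.
\]
The iteration therefore stops in some round $t\le K^2$.

\paragraph{The final prices give noncrossing families.}
Call a block \emph{cheap} if its pieces are adjacent, at $\cP_{2t}$, to an edge
of positive price. These pieces belonged to $\Gamma(U)$ in an earlier round.
In each such round the supply of $\Gamma(U)$ was less than $Km/4$. Hence there
are at most $K^2\cdot Km/(4K^4)$ cheap blocks, and the edges with a cheap end
weigh at most $m/4$. Call the other edges \emph{good}, and put
\[
 E_s=\{k\text{ good}:\ k\text{ is free, or }y_k<s/(2K)\le u_k\}.
\]
Suppose $k,k'\in E_s$ cross at $\cP_{2t}$. If neither is free and
$p_{k'}\le p_k$, then $y_k\ge u_{k'}\ge s/(2K)$, a contradiction. So let $k$ be
free, with witness $j$. Then $j$ reaches an end of $k'$, and $k'$ reaches an
end of $k$. Neither end is cheap, and $u_j,u_{k'}>0$. Thus $Yp_j>p_{k'}$ and
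$Yp_{k'}>p_k$, contradicting $Y^2p_j\le p_k$.

A good free edge has coverage one. A good nonfree edge belongs to a run of
consecutive families whose length is within one of $2K\max\{\lambda_k,0\}$.
So $|1-\chi_k-z_k|\le1/K$ for every good edge. It follows that
$\sum_kh_k|1-\chi_k-z_k|\le m/2$, and the stopping rule gives the lemma.
\end{proof}

\section{Matching the slots}\label{sec:matching}
\begin{lemma}[Rounding]\label{lem:rounding}
Given $t\le K^2$ and families $E_1,\dots,E_{2K}$ that are noncrossing at
$\cP_{2t}$, a deterministic polynomial-time algorithm schedules at least
$F-\dfc_{2t+1}(1-\chi)-\Cop-O(m)$ jobs.
\end{lemma}

\subsection{A deterministic sampling bound}
\begin{lemma}\label{lem:sample}
Let $V\in\mathbb Q^R$ be a function of at most $\nu$ independent variables
with explicitly listed distributions. Suppose each coordinate is an explicit
sum of terms depending on at most two variables, and changing one variable
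changes $V$ by at most $C$ in $\ell_1$-norm. Then values with
$\|V-\mathbb EV\|_1\le C\sqrt{R\nu}$ can be found in polynomial time.
\end{lemma}
\begin{proof}
Summing the Efron--Stein inequality~\cite{Ste86} over the coordinates gives
$\mathbb E\|V-\mathbb EV\|_2^2\le\nu C^2$. The squared norm expands into terms
that depend on at most four variables, so the method of conditional
expectations attains this bound. Now apply Cauchy--Schwarz.
\end{proof}

\subsection{Constructing the fractional matching}
\begin{proof}[Proof of Lemma~\ref{lem:rounding}]
Put $z=1-\chi$ and $\beta=D_0L_{2t}$. Compute a maximum flow in the repair
network at $\cP_{2t+1}$. Its value is $H=\sum_jz_jh_j-\dfc_{2t+1}(z)$.

\paragraph{Transfers and portions.}
Each edge--resource pair with positive flow is a \emph{repair transfer}. If
the resource is $(k,\omega)$, fix an end of $k$ that certifies the adjacency.
For each nonlocal job and each interior block where its marginal is positive,
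add an \emph{interior transfer} of that amount between the job and its own
slot. Thus a transfer $\tau$ has an amount $f_\tau$, a recipient, and a block.
The recipient reaches the block and fits the slot offered there. The total
amount is $H+\sum_jc_j\le F\le Km$.

In each part of $\cP_{2t+1}$, sort the transfers by nonincreasing processing
time of the recipient. Cut them into $K$ \emph{portions} of equal amount,
dividing transfers where necessary. Every recipient in a portion is compatible
with every slot offered in the preceding portion. We shall track two sums per
portion and a constant number of further sums. Their number is
$R=O(Km/L_{2t+1})$, and~\eqref{eq:constants} gives
\begin{equation}\label{eq:tests}
 K^5\beta\sqrt{Rm}=O(m).
\end{equation}

\paragraph{Choosing the groups.}
Let $I$ be an edge set. The \emph{planned demand} of a repair transfer with
recipient $j$ is $f_\tau\one[j\notin I]/z_j$. The \emph{planned supply} of a
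transfer using $(k,\omega)$ is $f_\tau\one[k\notin I]/z_k$. All other planned
demands and supplies equal $f_\tau$.

List the planned demand and supply of each portion, followed by
$\sum_{j\notin I}h_j$. This vector is affine in $\one_I$, and the coefficient
of edge $j$ has $\ell_1$-norm at most $3h_j$. Substituting $\chi$ for $\one_I$
turns each planned quantity into $f_\tau$. Apply
Lemma~\ref{lem:coordination} to the parts of $\cP_{2t}$, dividing weights and
coefficients by $KL_{2t}$. We obtain a set $I$ and groups of at most
$\beta\le D$ blocks. Call a job \emph{separated} if its boundary blocks lie in
different groups. The separated edges of $I$ weigh at most $2m$.
By~\eqref{eq:tests}, $\sum_{j\notin I}h_j\le\sum_jz_jh_j+O(m)$, and the planned
demands and supplies of the portions differ from their amounts by $O(m)$ in
total.

\paragraph{Supplies and demands in an outcome.}
Let each group $G$ independently draw its configurations from $\mu_G$,
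together with its opening and splitting choices. We define random supplies and
demands whose expectations are the planned ones. Each is the planned value
times $X/\mathbb EX$, for the following variable $X$.

For an interior supply, $X$ indicates that the slot occurs. For pieces, it
indicates that the block is split. For a supply from $(k,\omega)$ with
$k\notin I$ separated, it indicates that $k$ occurs at both ends with statuses
$\omega$. By the flow capacities, an interior slot supplies at most one, the
pieces of a block at most $Y$, and the two slots of $k$ together at most one.

If $k\notin I$ is not separated, then $X$ indicates that $k$ occurs at the
chosen end with the status prescribed there. A release slot of status $o$ then
supplies at most $\sum_{o'}h_k^{oo'}/a_k^o\le1$, and the deadline slot is
symmetric. At most one of these slots occurs. So the total boundary supply of
$k$ is at most the indicator that $k$ has a boundary slot. The first of these
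two variables has mean at most $h_k$, and the second has mean
$a_k+b_k\ge h_k$. Let $X_k$ be a convex combination of them with mean $h_k$.

For a repair demand of an edge $j\notin I$ that is not separated, take
$X=X_j$. These demands total at most $X_j$. For every other demand of a job
$j$, let $X$ indicate that $j$ has no boundary slot. This event has
probability $1-a_j-b_j+h_j\ge c_j+h_j$ if $j$ is separated, and
$1-a_j-b_j\ge c_j$ otherwise. So these demands total at most one.

\paragraph{Checking the capacities.}
Assign each local job that occurs to its own slot. Assign one unit of each
nonlocal job with a boundary slot to its own boundary slots, except that an
edge $j\notin I$ that is not separated gets only $1-X_j$. Call this the
\emph{baseline}. By the preceding bounds, it leaves room for all supplies in
the slots and for all demands at the jobs. Its expected value is at least
\[
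 F-\sum_jc_j-\sum_{j\notin I}h_j-2m .
\]
Now match the demand of each portion to the supply of the preceding portion,
up to the smaller of the two. The result is a feasible fractional matching.

Track the demand and supply of each portion, the baseline, the number of open
compartments, and $K$ times the number of split blocks. Changing the draw of
one group affects at most $2K\beta$ occurrences and $Y\beta$ pieces, so it
changes this vector by $O(K^5\beta)$. Lemma~\ref{lem:sample}
and~\eqref{eq:tests} give an outcome with total deviation $O(m)$. The first
portions, whose demand is unused, have total amount at most $m$. The
fractional matching of this outcome therefore has value at least
\[
 F-\sum_jz_jh_j+H-O(m)=F-\dfc_{2t+1}(z)-O(m).
\]
A maximum bipartite matching is at least as large. Compute one and apply
Lemma~\ref{lem:realize}.
\end{proof}

\section{The algorithm and its guarantee}\label{sec:main}
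\subsection{Rounding on many machines}
Here $M$ is arbitrary. An \emph{anchor} is a number $t+kp_j$, where $t$ is a
release time or deadline, $j$ is any job, and $k\in\{0,\dots,n\}$.

\begin{lemma}\label{lem:starts}
Some schedule with at least $(1-2\delta)\OPT$ jobs starts every job at an
anchor plus a sum of at most $2Q$ processing times.
\end{lemma}
\begin{proof}
Treat each machine of an optimal schedule separately. The release times and
deadlines cut time into elementary intervals. Call one \emph{crowded} if at
least $Q$ jobs run entirely inside it. In each crowded interval, delete the
job that crosses its left endpoint $t$, if any. Then run the inside jobs
consecutively from $t$, in order of nondecreasing length. This is feasible
because their windows contain the interval. Each such job $j$ starts by time
$t+(n-1)p_j$, so its closed execution interval contains an anchor. Hence the
closed span of any $Q$ consecutive jobs contains an anchor.

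Cut the job sequence into runs of $Q$ jobs. Mark an anchor in the span of each
complete run and delete the job crossing it, if any. Each of the two deletion
steps loses at most a $\delta$ fraction. Finally, shift all jobs as far left
as possible without passing a mark. The marks cut the sequence into stretches
of at most $2Q$ jobs, and release times are anchors, so the starts have the
required form.
\end{proof}

\begin{proposition}\label{prop:many}
A deterministic algorithm with running time $n^{O(Q)}\poly(N)$ schedules at
least $(1-(9\log_2M+22)/M-2\delta)\OPT$ jobs.
\end{proposition}
\begin{proof}
Use a variable for each job and each feasible start of the form in
Lemma~\ref{lem:starts}. Maximize the total mass, subject to mass at most one
per job and load at most $M$ at each start time. The value $F$ is at least
$(1-2\delta)\OPT$. It is also at least $M$, since $n>M$.

Initially all jobs are \emph{unsettled}. In one round, let $f$ be their total
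mass. Sort their positive variables by start time, and cut this list into
batches of mass in $[8,9)$, except for a lighter last batch. Do the same by
completion time. There are at most $f/4+2$ batches. Add a slack variable for
each job, and find a basic nonnegative solution of the job equations that
preserves the mass of every batch. Each job has a positive variable, so at
most $f/4+2$ jobs have more than one. The others are integral and become
settled. The new unsettled mass is at most $f/4+2$, and the total mass is
still $F$.

The load at a time is the mass started by then minus the mass completed by
then. Each term involves whole batches and part of at most one more, so it
changes by less than $9$. After $r=\lceil\log_4M\rceil$ rounds, the load is at
most $M+18r$, and the unsettled mass is at most $F/M+8/3\le4F/M$. Color the
settled intervals with $M+18r$ colors and keep the $M$ largest classes. They
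contain at least $(1-(18r+4)/M)F$ jobs, and $18r\le9\log_2M+18$.
\end{proof}

\subsection{Combining the guarantees}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run the algorithm of Proposition~\ref{prop:many}. For $M\ge5000$ we have
$(9\log_2M+22)/M<1/34$, and this suffices. For $M<5000$, also run the
preprocessing, solve the relaxation, and apply Lemmas~\ref{lem:prices}
and~\ref{lem:rounding}. Unless preprocessing already found an optimum,
Lemma~\ref{lem:account} and~\eqref{eq:LP} show that this second schedule has
at least
\[
 F-\frac18\sum_jg_j-\Cop-O(m)\ge\frac{33}{34}F-O(m)
 \ge\Bigl(\frac{33}{34}-O(\delta)\Bigr)\OPT
\]
jobs. Choose $\delta$ sufficiently small relative to $\varepsilon$ and return
the larger schedule.

The numbers $K$ and $D$ are bounded in terms of $\varepsilon$. The algorithm
solves explicit linear programs and flow problems of size
$n^{O_\varepsilon(1)}$, and all its numbers have polynomial encoding length.
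In Proposition~\ref{prop:many} the encoding length grows by only a polynomial
additive amount per round, since the constraint matrices have entries $0$ and
$1$.
\end{proof}

\section{A matching lower bound}\label{sec:hard}
A \emph{formula} is a list of clauses, each consisting of three unnegated
variables, possibly repeated. A clause is satisfied if exactly one of its
three entries is true. The formula is \emph{$d$-ordered} if it comes with
linear orders on the variables and on the clauses, and with a partition of the
occurrences into $d$ order-preserving matchings between them.
Appendix~\ref{app:formulas} proves the following.

\begin{lemma}\label{lem:formulas}
For some constants $d$ and $\gamma>0$, it is NP-hard to distinguish
satisfiable $d$-ordered formulas from those in which every assignment violates
at least a $\gamma$ fraction of the clauses.
\end{lemma}

\subsection{Three permutations}
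Write $[M]=\{1,\dots,M\}$.
\begin{lemma}\label{lem:perm}
For $M\ge12$ there are permutations $\pi_1=\mathrm{id},\pi_2,\pi_3$ of $[M]$
with the following property. If $Z\subseteq[M]$ has density
$\theta\in[1/4,3/4]$, then for some $i$ and $r$,
\[
 |\{t\in Z:\pi_i(t)\le r\}|-\theta r\ge\tfrac1{48}\log_4(M/12).
\]
\end{lemma}
\begin{proof}
Recursively divide each interval of size $s\ge12$ into consecutive intervals
$A,B,C$, with $|A|=\lfloor s/3\rfloor$ and $|B|=|A|+1$. Each has size at least
$s/4$. The three orders list them as $ABC$, $BCA$, and $CAB$. Intervals of
size less than $12$ keep their natural order.

Put $e(X)=|Z\cap X|-\theta|X|$. For an interval $X$ of the recursion, let
$P(X)$ be the sum, over the three orders, of
$e(\text{elements before }X)+e(X)/2$. Then $P([M])=0$. Passing to the child
$A$, $B$, or $C$ changes $P$ by
\[
 \tfrac12(e(C)-e(B)),\qquad\tfrac12(e(A)-e(C)),\qquad\tfrac12(e(B)-e(A)),
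\]
respectively. These numbers sum to zero. The last has absolute value at least
$1/8$, since $e(B)-e(A)+\theta$ is an integer. So some child gains at least
$1/16$, and some leaf has $P\ge\log_4(M/12)/16$. Finally, $P$ is half the sum
of $e$ over six prefixes.
\end{proof}

Let $m=\lfloor M/2\rfloor$. For $t\le m$, the permutation $\mathrm{sw}$
exchanges $t$ and $m+t$, and the permutation $\mathrm{sh}$ sends $t$ to $2t-1$
and $m+t$ to $2t$. Both fix $M$ when $M$ is odd. Define nine pairs of
permutations:
\[
\begin{array}{c|ccccccccc}
 i&1&2&3&4&5&6&7&8&9\\\hline
 \sigma_i^L&\mathrm{id}&\mathrm{sw}&\mathrm{sh}&\mathrm{id}&M+1-\pi_3&\mathrm{id}&\mathrm{sw}&\mathrm{sh}&\mathrm{id}\\
 \sigma_i^R&\mathrm{id}&\mathrm{sw}&\mathrm{sh}&\mathrm{id}&\pi_2&\mathrm{id}&\mathrm{sw}&\mathrm{sh}&\mathrm{id}
\end{array}
\]
The outer columns will force a set to be evenly spread. The middle column will
then bring in Lemma~\ref{lem:perm}.

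\subsection{The scheduling instance}
Fix a $d$-ordered formula in which every variable occurs.

\paragraph{Stations.}
We build a bipartite multigraph of left and right \emph{stations}. Edges have
\emph{increments} and stations have \emph{quotas}. A variable with $k\le d$
occurrences has left stations $L_1,\dots,L_9$ and right stations
$R_1,\dots,R_9$, all with quota $2k$. It has edges $b_i=L_iR_i$ with increment
$2k$. For $i\le8$ it has two parallel edges $a_i,c_i$ from $L_i$ to $R_{i+1}$,
each with increment $k$. A clause has a right station with quota $4$ and a
left station with quota $2$. Each occurrence gives two edges with increment
$2$, joining $L_9$ to the right clause station and $R_1$ to the left clause
station. Increments and quotas both total $38$ per occurrence.

On each side, list the stations of the variables in order and then those of
the clauses in order. The edges split into a constant number $R$ of
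order-preserving matchings, which we call \emph{colors} $1,\dots,R$. On the
time axis, place the left stations in order and then the right stations in
reverse order. The edges of one color are now strictly nested.

\paragraph{Jobs.}
Let $W$ be a large integer constant and $\eta$ a small unit fraction. If $e$
has color $i$ and encloses $\rho$ edges of that color, put
$|e|=W^{R+1}+W^i+\rho\eta$. The edge has $M$ \emph{light} jobs of nominal
length $|e|$, and $M$ \emph{heavy} jobs whose nominal length is greater by the
increment. Each of these two families is indexed by $[M]$. The windows run
from the beginning of the left station to the end of the right station.

A station's length is its quota plus the sum of $|e|$ over its edges. Before,
between, and after the stations are \emph{walls} of length one. Each wall is
the window of $M$ jobs of length one.

\paragraph{Perturbations.}
Put $\eta_1=\eta/(10RM)$ and $\eta_2=\eta_1/(10M)$. For the jobs with index $t$
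of $a_i$, $b_i$, and $c_i$, respectively, add to the nominal length
\[
 (t-\tfrac12)\eta_1,\qquad -t\eta_1+\sigma_i^L(t)\eta_2,\qquad -t\eta_2 .
\]
The stations $L_1,\dots,L_8$ and $R_2,\dots,R_9$ are \emph{inner}. Each has two
\emph{tracks}: heavy $a$, light $b$, heavy $c$; and light $a$, heavy $b$, light
$c$. The nominal lengths $A,B,C$ in a track sum to the length of the station.

Measure time forward from the beginning of a left station and backward from
the end of a right station. At an inner station, narrow the windows as
follows. The $c$-jobs of a track may not begin before $A+B-1/2$. Its $b_i$-job
with index $t$ may not begin before
$A+t\eta_1+(\sigma(t)-\sigma_i^L(t))\eta_2$, where $\sigma=\sigma_i^L$ at $L_i$
and $\sigma=\sigma_i^R$ at $R_i$.

Three jobs of a track, with indices $s,t,w$, fit on one machine in the station
if and only if
\begin{equation}\label{eq:fit}
 s\le t\qquad\text{and}\qquad\sigma(t)\le w .
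\end{equation}
Indeed, the windows force the order $a,b,c$. If $s>t$, the total length is too
large. If $s\le t$, the earliest completion of the $b$-job is
$A+B+\sigma(t)\eta_2$, and the latest start of the $c$-job is $A+B+w\eta_2$.

The \emph{rounded length} of a job or station is the nearest integer. Choose
$\eta$ inverse polynomial, so that all absolute rounding errors together are
below $1/2$. Scaling then gives polynomially bounded integral data.

\subsection{Completeness and soundness}
\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Suppose the formula is satisfiable. For a true variable, send the light
$b$-jobs and the heavy $a$- and $c$-jobs to their left stations. Send its heavy
occurrence jobs to their left stations as well, and all its other jobs to the
right. For a false variable do the opposite. Every quota is met. At inner
stations, use~\eqref{eq:fit} with $s=t$ and $w=\sigma(t)$. At $L_9$ and $R_1$
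the only perturbations are negative. Thus all jobs are scheduled.

Conversely, take a schedule that omits $E$ jobs. Constants below are
independent of $M$.

\paragraph{Almost all bins are perfect.}
A \emph{bin} is a station on one machine. It is \emph{perfect} if the machine
runs a wall job in both adjacent walls, and the rounded lengths of the jobs
between them sum to the rounded length of the station. The wall jobs on a
machine cut it into segments. In each segment the rounded load is at most the
rounded length. The rounded length of all jobs is $M$ times that of the
horizon, and each job has bounded length. So the deficits of the segments
total $O(E)$, and only $O(E)$ bins are imperfect.

Comparing digits in base $W$ shows that a perfect bin has exactly one job of
each color present at its station, and no other job. The increments of its
heavy jobs sum to the quota. Suppose one of its jobs belongs to an edge not
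incident with the station. That edge encloses the station's own edge of the
same color, so its value of $\rho$ is larger. The excess $\eta$ outweighs all
perturbations in the bin, which is impossible.

Thus a perfect bin holds one job of each incident edge. At an inner station
these jobs come from one track. At $L_9$, the occurrence jobs are all heavy if
the $b$-job is light, and all light otherwise.

\paragraph{A variable cannot be balanced cheaply.}
Fix a variable $v$. Let $E_v$ be one plus the number of imperfect bins at its
stations and their neighbors. The signs $\approx$ and $\lesssim$ allow an
error $O(E_v)$. All but $O(E_v)$ of the $2M$ jobs of any edge of $v$ lie in
perfect bins of that edge's two stations.

Let $Z_i$ be the set of indices of light $b_i$-jobs in perfect bins of $L_i$.
Put $F_i^\pi(r)=|\{t\in Z_i:\pi(t)\le r\}|$ and $F_i=F_i^{\mathrm{id}}$. Let
$A_i(r)$ and $C_i(r)$ count the heavy $a_i$- and $c_i$-jobs with index at most
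$r$ in those bins. At $L_i$, condition~\eqref{eq:fit} gives $F_i\le A_i$ and
$C_i\le F_i^{\sigma_i^L}$. At $R_{i+1}$ it applies to the complementary index
sets, and gives $r-F_{i+1}(r)\lesssim r-A_i(r)$ and
$r-C_i(r)\lesssim r-F_{i+1}^{\sigma_{i+1}^R}(r)$. Hence
\begin{equation}\label{eq:chain}
 F_i\lesssim F_{i+1},\qquad
 F_{i+1}^{\sigma_{i+1}^R}\lesssim F_i^{\sigma_i^L}\qquad(1\le i\le8).
\end{equation}
In particular, every $|Z_i|\approx\theta_vM$, where $\theta_v=|Z_5|/M$. The
first four columns give
\[
 F_1\lesssim F_2\lesssim F_3\lesssim F_4\lesssim F_3^{\mathrm{sh}}
 \lesssim F_2^{\mathrm{sw}}\lesssim F_1 .
\]
Put $G(r)=F_4(r)-\theta_vr$. For $r\le m$, the relation for $\mathrm{sw}$ says
$G(m+r)-G(m)\approx G(r)$. The relation for $\mathrm{sh}$ says
$G(2r)\approx G(r)+G(m+r)-G(m)\approx2G(r)$. Since $G(2m)\approx0$, we get
$G(m)\approx0$. With $\mu=\max_{r\le m}|G(r)|$, it follows that
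$2\mu\lesssim\max_r|G(r)|\lesssim\mu$. Thus $F_4(r)\approx\theta_vr$ for all
$r$. The last four columns give $F_6(r)\approx\theta_vr$ in the same way.

Now~\eqref{eq:chain} yields $F_5(r)\lesssim\theta_vr$,
$F_5^{\pi_2}(r)\lesssim\theta_vr$, and
\[
 F_5^{\pi_3}(r)=|Z_5|-F_5^{\sigma_5^L}(M-r)\lesssim\theta_vr .
\]
By Lemma~\ref{lem:perm}, there is $c_0>0$ such that, for large $M$, the bound
$E_v\le c_0\log M$ implies $\theta_v\notin[1/4,3/4]$.

\paragraph{Decoding an assignment.}
Make $v$ true when $\theta_v>1/2$. An occurrence of $v$ places
$\approx\theta_vM$ light jobs in perfect bins of its right clause station, and
each such bin has exactly one light job. Suppose all variables of a clause
have $E_v\le c_0\log M$. Then their three densities sum to $1+O(\log M/M)$ and
avoid $[1/4,3/4]$. For large $M$, exactly one of them is true.

If a $\gamma$ fraction of the $q$ clauses is violated, at least $\gamma q/d$
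variables therefore have $E_v>c_0\log M$. Each bin is counted for at most three
variables, so $E=\Omega(q\log M)$. The instance has $O(qM)$ jobs, and
Lemma~\ref{lem:formulas} completes the proof.
\end{proof}

\appendix
\section{Proof of the coordination lemma}\label{app:coordination}
We represent each family by a piecewise monotone map of the line. Each vertex
will point along one family. Such pointers yield small groups, and different
choices of pointers can be mixed group by group.

Choose an integer $\tau$ with
$\zeta:=\frac2\tau\sum_{i\le\tau}1/i\le1/(8K^2)$, and put $r=2\tau$. An integer
$\Lambda$, depending only on $K$, will be fixed at the end. Set
$D_0=\Lambda^{2K}(\Lambda^{2K}+1)^r$. If $\nu\le D_0$, use one group and
$I=\varnothing$. Assume from now on that $\nu>D_0$.

The \emph{span} of an edge is the distance between its ends. Choose
$\ell\in\{\Lambda,\dots,\Lambda^{2K}\}$ so that the edges with span in
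$(\ell/\Lambda,\ell]$ weigh at most $\nu/(4K)$. Edges with larger span are
\emph{long}, and edges with smaller span are \emph{short}. A quantity is
\emph{small} if it is at most $C\nu/\ell$, with $C$ computable from $K$ and
independent of $\Lambda$.

\subsection{Ribbons and window minima}
Identify vertex $x$ with the cell $[x,x+1)$, and cut the line into \emph{grid
intervals} of $\ell$ cells. The long edges of one family between two given
grid intervals form a \emph{ribbon}. The number of ribbons is small. Ignore
those of weight less than one; their total weight is small. Each grid interval
is then joined by ribbons to at most $\ell$ others.

For each family, give the ends of its edges distinct points inside their cells
so that the resulting chords do not cross. To do so, list in each cell the
leftward edges by increasing span and then the rightward edges by decreasing
span, nesting parallel edges. The chords of a ribbon are nested. The convex
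hulls of its two sets of endpoints are its \emph{hulls}. The hulls of one
family are disjoint, because a chord that starts between two chords of a
ribbon and leads to a third grid interval crosses one of them.

Let $\pi_i$ exchange the two hulls of each ribbon of $E_i$ by a decreasing
piecewise linear map that matches the ends of each chord, and let it fix all
other points. It is an involution. Let $X_0$ consist of the endpoints of all
hulls and grid intervals. For a finite $X\supseteq X_0$, put $X^{(0)}=X$ and
$X^{(j)}=X^{(j-1)}\cup\bigcup_i\pi_i(X^{(j-1)})$. Then
$|X^{(j)}|\le(2K+1)^j|X|$, and for $j\ge1$:
\begin{equation}\label{eq:segments}
 \text{each $\pi_i$ maps a segment avoiding $X^{(j)}$ monotonically onto a
 segment avoiding $X^{(j-1)}$.}
\end{equation}

\begin{lemma}\label{lem:window}
Given finitely many weighted words $w_0\cdots w_r$, one can find in polynomial
time indices $a<b<r$ and an order on the letters such that
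$\min(w_a,\dots,w_b)=\min(w_{a+1},\dots,w_{b+1})$ for all but a $\zeta$
fraction of the weight.
\end{lemma}
\begin{proof}
Choose $a\in[0,\tau)$, $b\in[\tau,2\tau)$, and the order uniformly at random.
If the minima differ, then $w_a$ or $w_{b+1}$ is the least letter of its
window and occurs there only once. Fix $b$. Over those $a$ for which $w_a$
occurs only once, the windows have different numbers of distinct letters. So
the first event has probability at most $\zeta/2$. The second is symmetric.
Try all $a,b$, and build the order by conditional expectations.
\end{proof}

\subsection{Pointers}
A \emph{pointer map} assigns a family to each vertex, with a small number of
changes between consecutive vertices. It \emph{captures} a long edge at an end
if the edge lies in a retained ribbon of the family assigned to that end.

\begin{lemma}\label{lem:groups}
From a pointer map one can compute groups of size at most $D_0$, with a small
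number of changes of group between consecutive vertices. The captured edges
between different groups weigh at most $\zeta\nu$ plus a small amount.
\end{lemma}
\begin{proof}
Let $f$ act on each cell by the map $\pi_i$ of its family. The letter of a
point is its grid interval. The \emph{label} of $z$ is the least letter among
$f^a(z),\dots,f^b(z)$. A captured edge has endpoints $z$ and $f(z)$. By
Lemma~\ref{lem:window}, their labels agree except on weight $\zeta\nu$.

Let $X$ consist of $X_0$ and the points where the pointer map changes.
By~\eqref{eq:segments}, the label is constant on segments avoiding $X^{(r)}$.
Group the vertices by the labels of their midpoints. Only a small number of
cells meet $X^{(r)}$, which gives both small bounds. A label is at most $r$
ribbon steps from the grid interval of its vertex, so a group has at most
$\ell(\ell+1)^r\le D_0$ vertices.
\end{proof}

\begin{lemma}\label{lem:orient}
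For any two of the families one can compute a pointer map that captures all
their long edges, except for weight $\zeta\nu$ plus a small amount.
\end{lemma}
\begin{proof}
Number the two families $0$ and $1$. A state is a pair $(z,i)$ with
$i\in\{0,1\}$. It moves to $(\pi_i(z),1-i)$ if $z$ lies in a hull of family
$i$, and otherwise stays fixed. Its letter is $i$ together with the component
of $\mathbb R\setminus X_0^{(r)}$ containing $z$. Each point of $X_0^{(r)}$
counts as a component of its own.

The states $(z,0)$ and $(z,1)$ meet no common letter within $r$ steps.
Otherwise their moves combine into a path $z_0,\dots,z_p$ that alternates
between $\pi_0$ and $\pi_1$, where $p<2r$ is odd and $z_0,z_p$ lie in one
component. The sequence of maps reads the same from both ends. Apply the first
$(p-1)/2$ maps to $z_0$ and $z_p$. By~\eqref{eq:segments}, the two middle
points of the path are equal or are joined by a segment avoiding $X_0$. This
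is impossible, since they lie in opposite hulls of a ribbon.

Label each state by the least letter in steps $a,\dots,b$. The two states at a
point have different labels, and the point \emph{prefers} the family with the
smaller one. Let $z,z'$ be the endpoints of a retained edge of family $i$.
Apply Lemma~\ref{lem:window} to the words starting at $(z,i)$ and $(z',i)$,
using one family for each edge. Except on weight $\zeta\nu$, the label of
$(z,i)$ equals that of $(z',1-i)$, and the label of $(z',i)$ equals that of
$(z,1-i)$. Then one of $z,z'$ prefers $i$. Preferences are constant on segments
avoiding $X_0^{(2r)}$, a set of small size. Give each vertex the preference of
its midpoint.
\end{proof}

\subsection{Mixing the pairs of families}
\begin{proof}[Proof of Lemma~\ref{lem:coordination}]
Put $P_s=E_s\cup E_{s+K}$, and let $\psi_s$ be its pointer map from
Lemma~\ref{lem:orient}. Start with $\varphi_1=\psi_1$ and $I_1=P_1$. For
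$s=2,\dots,K$, compute the groups of $\varphi_{s-1}$ by
Lemma~\ref{lem:groups}, and select some of them to \emph{switch}. Let
$\varphi_s$ equal $\psi_s$ on these groups and $\varphi_{s-1}$ elsewhere. It
is again a pointer map.

For each edge, designate an end at which $\psi_s$ captures it, or any end if
there is none. If the designated end switches, put the edge in $I_s$ exactly
when it lies in $P_s$. Otherwise put it in $I_s$ exactly when it lies in
$I_{s-1}$.

The long edges of $I_s$ not captured by $\varphi_s$ weigh at most
$(2s-1)\zeta\nu$ plus a small amount. Indeed, take a long edge of $I_s$. If
its designated end switches, it is captured there, apart from the exceptions
in Lemma~\ref{lem:orient}. Otherwise it lies in $I_{s-1}$. Apart from the
earlier exceptions and those in Lemma~\ref{lem:groups}, it is captured by
$\varphi_{s-1}$ and both its ends lie in one group. That group does not
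switch, so the edge remains captured.

If the groups switch independently with probability $1/s$, then
$\mathbb E\one_{I_s}=(1-1/s)\one_{I_{s-1}}+\one_{P_s}/s$. One switch changes
$\sum_{e\in I_s}v_e$ by at most $3D_0$. Use Lemma~\ref{lem:sample} to select
the switches with deviation at most $3D_0\sqrt{R\nu}$. Since $\chi$ is the
average of the vectors $\one_{P_s}$, the set $I=I_K$ satisfies the required
norm bound.

Output the groups of $\varphi_K$. The long edges of $I$ between groups weigh
at most $2K\zeta\nu\le\nu/(4K)$ plus a small amount. A short edge between
groups has its left end among the $\ell/\Lambda$ vertices preceding a change
of group. Including the edges of intermediate span, the total is at most
$\nu/(2K)+C\nu/\Lambda$, with $C$ independent of $\Lambda$. Take
$\Lambda\ge2KC$.
\end{proof}

\section{Ordered formulas}\label{app:formulas}
We prove Lemma~\ref{lem:formulas}. Besides the PCP theorem~\cite{ALMSS98}, we
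use the following results. Distances are relative Hamming distances.
\begin{enumerate}
\item \emph{Low-degree test}~\cite{ALMSS98}. Let the prime $p$ exceed a
suitable constant times $d^3$. If a function $\mathbb F_p^\nu\to\mathbb F_p$
is $\Omega(1)$-far from all polynomials of degree at most $d$, then its
restriction to a random line has expected distance $\Omega(1)$ from the
univariate polynomials of degree at most $d$.
\item \emph{Linearity test}~\cite{BLR93}. If
$T:\mathbb F_2^\nu\to\mathbb F_2$ is $\Omega(1)$-far from all affine
functions, then $T(w)+T(w+e)+T(w+e')+T(w+e+e')\ne0$ with probability
$\Omega(1)$.
\item \emph{Proofs of proximity}~\cite{BGHSV06,DR06}. For fixed $\rho>0$, a
Boolean circuit can be converted in polynomial time into a nonadaptive
verifier with polynomially many random strings. It reads $O(1)$ bits of the
input and of an auxiliary proof. Each satisfying input has a proof that is
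always accepted. An input $\rho$-far from all satisfying inputs is rejected
with probability at least $1/2$, whatever the proof.
\item \emph{Monotone expanders}~\cite{BY13}. For some $c>0$ and every large
$s$, one can construct in polynomial time $O(1)$ strictly increasing partial
maps on $[s]$ such that each $A$ with $|A|\le s/2$ has at least $(1+c)|A|$
images.
\item \emph{Gadgets}~\cite{Sch78}. Every Boolean relation is defined by a
formula, in the sense of Section~\ref{sec:hard}, with existentially quantified
auxiliary variables.
\end{enumerate}

\subsection{Triangular systems}
A map on $V=\mathbb Z_{N_1}\times\dots\times\mathbb Z_{N_h}$ is
\emph{triangular} if it adds to each coordinate an amount depending only on
the earlier coordinates. Such a map is a bijection. A \emph{system} of depth
$h$ and width $k$ has Boolean variables $Z\times V$, with $|Z|\le k$, and a set
$C$ of seeds. For each $(c,v)\in C\times V$ it has a constraint on the
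variables $(z_{c,i},f_{c,i}(v))$, $i=1,\dots,q$. The arity $q$ is constant,
each $f_{c,i}$ is triangular, and the predicate may depend on both $c$ and
$v$.

The gap problem is to distinguish satisfiable systems from those in which
every assignment violates a constant fraction of the constraints. By the PCP
theorem it is NP-hard for depth zero and width $n$, the size of the instance.
We reduce the width to one while keeping the depth constant.

The following device replaces addition in $\mathbb F_p^\nu$ by addition in one
cyclic group. Put $B=2\nu p$ and $S=B^\nu$, and write elements of
$\mathbb Z_S$ in base $B$. Call $x$ \emph{safe} if all its digits are at most
$B-p$. At least half of the elements are safe. For $y\in\mathbb F_p^\nu$, let
$\bar y$ be the number with digits $y_i\in\{0,\dots,p-1\}$. A table $T$ on
$\mathbb Z_S$ gives tables $T^x(y)=T(x+\bar y)$ on $\mathbb F_p^\nu$. Suppose
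$T$ evaluates a polynomial $P$ at the digit vector modulo $p$. For safe $x$ no
carry occurs, so $T^x$ is a translate of $P$. Translation preserves the top
homogeneous part, and we store the assignment there.

\subsection{Reducing the width}
\paragraph{From width $k$ to $(\log k)^{O(1)}$.}
Put $s=\lceil\log k\rceil$, $\nu=1+\lceil\log k/\log s\rceil$, and $d=\nu s$.
Take a sufficiently large prime $p=\Theta(d^3)$. Identify $Z$ with a subset of
$\{0,\dots,s-1\}^{\nu-1}$, and put $e_z=(1,z)$. Given an assignment,
interpolation and homogenization give a form $P_v$ of degree $d$ for each
$v\in V$, such that $P_v(e_z)$ is the value of $(z,v)$. For any polynomial $P$
of degree at most $d$, the coefficient of $t^d$ in $P(w+te)$ is its
degree-$d$ part evaluated at $e$.

Consider a family of tables on $\mathbb F_p^\nu$ indexed by $V$. The
\emph{outer test} picks $c,v$ and $w,e\in\mathbb F_p^\nu$ at random. For each
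$i$, it reads the table of $f_{c,i}(v)$ on the lines $w+te$ and
$w+te_{z_{c,i}}$. It accepts if all restrictions have degree at most $d$, and
the coefficients of $t^d$ on the second lines are bits satisfying the
predicate. Translates of the forms of a satisfying assignment always pass.

For soundness, decode each table that is $1/(100q)$-close to a polynomial of
degree at most $d$. Evaluate its degree-$d$ part at the points $e_z$, and use
$0$ wherever this does not define a bit. Let $(c,v)$ be violated by the
resulting assignment. If one of its tables is not close, the low-degree test
applies to the first line. Otherwise, with probability at least $9/10$, every
second line agrees with its polynomial on at least $9/10$ of its points. In
both cases the view is $\Omega(1)$-far from all accepted views with
probability $\Omega(1)$. This remains true when field elements are written in
a Hadamard code of length $O(p)$, by decoding each symbol to a nearest
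codeword. For each of the constantly many predicates, take a proximity
verifier for the accepted binary views. Pad these verifiers to have equally
many random strings.

Identify the set $\Sigma$ of triples $\sigma=(c,w,e)$ with a cyclic group, and
put $V'=\Sigma\times\mathbb Z_S\times V$. The new set $Z'$ consists of the
positions in one codeword and in the proximity proofs, so
$|Z'|=(\log k)^{O(1)}$. The codeword at $(\sigma',x,v)$ is meant to encode
$T_v(x)$, the value of $P_v$ at the digits of $x$. The coordinate $\sigma'$
merely indexes copies of these tables.

A new seed consists of a shift $u\in\Sigma$, a predicate, and a random string
of its verifier. Its constraint at $(\sigma,x,v)$ is trivially true unless $x$
is safe and the predicate is that of $(c,v)$. In that case the verifier runs
on the proof stored at $(\sigma,x,v)$ and on the outer view of the tables
$T^x$ in copy $\sigma+u$. Each query goes to $(\sigma,x,v)$ or to
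\[
 (\sigma+u,\ x+\bar y,\ f_{c,i}(v)),
\]
where $y$ and $f_{c,i}$ depend only on $\sigma$ and the new seed. These maps
are triangular, and the queried position in $Z'$ depends only on the new seed.

Completeness follows from the translation property. For soundness, condition
on $\sigma+u$ and on a safe $x$. This fixes a family of tables and leaves
$\sigma$ and $v$ uniform, so a constant fraction of the constraints fails.
Since $p^\nu$ and $S$ are $k^{O(1)}$, the reduction is polynomial. Two
applications give depth four and width $(\log\log n)^{O(1)}$.

\paragraph{From width $(\log\log n)^{O(1)}$ to one.}
Now take $p=2$ and $\nu=k$. Let the $e_z$ be unit vectors and the $P_v$ linear
forms. The new variables are the bits $T_v(x)$, indexed by
$\mathbb Z_S\times V$, where $S=(4k)^k=n^{o(1)}$. A new seed is $(c,w,e,e')$.
Its constraint at $(x,v)$ is trivially true for unsafe $x$. Otherwise it
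applies the linearity test to each table $T=T^x_{f_{c,i}(v)}$, and evaluates
the predicate on the bits $T(w)+T(w+e_{z_{c,i}})$. The arity is constant and
the query maps are triangular. For each safe $x$, decode the tables that are
close to affine functions. As before, each violated constraint is then
detected with constant probability.

\subsection{Bounding the occurrences}
\begin{proof}[Proof of Lemma~\ref{lem:formulas}]
Take a system of width one and constant depth. Replace variable $v$ by copies
$(c,i,v)$, and let constraint $(c,v)$ read the copies $(c,i,f_{c,i}(v))$. Each
copy is read exactly once. Order the copies and the constraints
lexicographically. Fix $i$ and the set of coordinates in which the addition
wraps around. On the corresponding constraints, the map
$(c,v)\mapsto(c,i,f_{c,i}(v))$ is strictly increasing. Indeed, for equal $c$,
the first coordinate in which two arguments differ receives the same shift in
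both. The incidences thus split into $O(1)$ order-preserving matchings.

Take a monotone expander $\{\phi_j\}$ on $C\times[q]$. For each $j$, each $u$
in the domain of $\phi_j$, and each $v$, require the copies $(u,v)$ and
$(\phi_j(u),v)$ to be equal. List these constraints last, ordered by
$(j,u,v)$. Their incidences also form $O(1)$ order-preserving matchings. By
expansion, the number of copies that disagree with the majority value of their
variable is at most a constant times the number of violated equalities. So the
gap stays constant, as in~\cite{PY91}.

Finally, replace each constraint by a formula of constant size with private
auxiliary variables. Order the new clauses by their parent constraints. Order
the auxiliary variables in the same way, after the other variables. Classify
each occurrence by its position in the gadget, the type of the gadget, and the
matching of the old incidence, if there is one. This gives $O(1)$
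order-preserving matchings, and the gap shrinks by only a constant factor.
\end{proof}

\end{document}
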